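\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}
\title[Smooth pencils of cubic surfaces]{Birational rigidity of smooth pencils of cubic surfaces with arbitrary singular fibers.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{corollary}[theorem]{\sc Corollary}
\newtheorem{conjecture}[theorem]{\sc Conjecture}
\newtheorem{definition}[theorem]{\sc Definition}
\numberwithin{equation}{section}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZA}{{\mathbb Z}}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\wt}{\operatorname{wt}}

\begin{document}
\begin{abstract}
We solve the birational rigidity problem for all smooth Mori fibrations on cubic surfaces over $\PP^1$, with no restriction on the singular fibers. Grinenko's criterion holds except for explicitly described members of one family.
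\end{abstract}
\maketitle

\section{Notions and results.}

The Minimal Model Program replaces a uniruled complex threefold by a Mori fibration, and one wants to know when the outcome is unique. A Mori fibration $V/S$ is {\it birationally rigid} if every birational map onto a Mori fibration $V'/S'$ is {\it square}, that is, covers a birational map $S\dasharrow S'$.

Let $V/\PP^1$ be a Mori fibration on del Pezzo surfaces and $F$ the class of a fiber. It satisfies the {\it $K$-condition} if $m\ge0$ whenever $|-nK_V+mF|$ contains a mobile linear system.

\begin{conjecture}[Grinenko \cite{G1,G3}]
In degrees 1, 2 and 3, rigidity is equivalent to the $K$-condition.
\end{conjecture}

For smooth $V$, Grinenko settled degree 1 in \cite{G1} and treated degree 2 in \cite{G1,G2}. The necessity of the $K$-condition is the subject of \cite{G3}. In degree 3, Pukhlikov \cite{P} proved rigidity when $K_V^2$ is not interior to the Mori cone and each singular fiber has a single node. Sobolev \cite{So} studied a family outside this range, and Brown, Corti and Zucconi \cite{BCZ} charted the families and many of their links. Counterexamples with singular total space appear in \cite{BCZ,A}.

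We settle the smooth case of degree 3. One family plays a special role. It consists of the hypersurfaces
\begin{equation}\label{fam}
C(x,y,z)+tQ(x,y,z)+t^2L(x,y,z)+t^3N=0
\end{equation}
in $\PP(\mc O^3\oplus\mc O(2))$, where the coefficients of $C,Q,L,N$ have degrees $0,2,4,6$ in the coordinate $s$ on the base. An {\it Eckardt point} is a smooth point of a fiber at which the tangent section has multiplicity 3.

\begin{definition}
A smooth variety (\ref{fam}) is exceptional if it has an Eckardt point $p$ of one of two kinds.
\begin{itemize}
\item[(A)] $t(p)=0$.
\item[(B)] $t(p)\ne0$, and the following holds. Move $p$ to $(0:0:0:1)$ over $s=0$ and choose $z$ so that the surface $z=0$ is singular at $p$. Then $L(x,y,0)=s\,l(x,y)+O(s^2)$, where $l$ is non-zero and divides $C(x,y,0)$.
\end{itemize}
\end{definition}

\begin{theorem}\label{main}
A smooth Mori fibration on cubic surfaces over $\PP^1$ is birationally rigid if and only if it satisfies the $K$-condition and is not exceptional.
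\end{theorem}

Every smooth variety (\ref{fam}) satisfies the $K$-condition, since $K$-trivial sections sweep out the surface $t=0$. So the exception is needed. For example, take $x^2z+y^3+z^3+N(s)t^3=0$, where $N$ has six simple roots. This is a Mori fibration, because the monodromy $t\mapsto e^{2\pi i/3}t$ has quotient $\PP^2$. The substitution $w=sx$ turns the surfaces $z=cs^2t$ into del Pezzo surfaces $cw^2+y^3+c^3s^6+N(s)=0$ of degree 1.

The main difficulty lies in fibers with a non-reduced plane section, which lead to non-Gorenstein models and to multiple fibers. Section 3 classifies the maximal singularities in an arbitrary fiber. Sections 2 and 4 contain the global inequalities.

The Gorenstein links that we use are known (see \cite{C2,Ko,Ch}). The use of Geiser involutions in section 3 is suggested by \cite{CPW}. We rely on the Sarkisov program \cite{C1}, on inversion of adjunction and connectedness \cite{KM}, and on two further results.
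\begin{itemize}
\item If a mobile pair $(V,M)$ has an isolated non-canonical center at a smooth point of a threefold, then some weighted blow-up with weights $(1,a,b)$ has $\ord M>a+b$ (\cite{Ka} with \cite[2.10]{C1}).
\item A fiber of a terminal del Pezzo fibration of degree 3 has multiplicity at most 3. Indeed, by \cite[Theorem 1.1]{MP} the only larger multiplicities are 4, 5 and 6, and they occur only in degrees 4, 5, 6 and 8.
\end{itemize}

\section{Smooth varieties with a pencil of cubic surfaces.}

\subsection{The essential construction.}
Fix a smooth Mori fibration $V/\PP^1$ on cubic surfaces. Plane sections of its generic fiber are irreducible over $\CC(\PP^1)$. A {\it model} is a relative cubic $W\subset\PP(\mc E)$ with the same generic fiber. We normalize $\mc E$ so that the tautological class is $H=-K_{W/\PP^1}$, and write
$$\mc E=\bigoplus\mc O(-f_i),\qquad f_1\ge f_2\ge f_3\ge f_4,\qquad h=\sum f_i.$$
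The coordinate $x_i$ is a section of $H+f_iF$, and $W\sim3H+hF$. So the coefficient of $x_ix_jx_k$ has degree $h-f_i-f_j-f_k$, and $H^3=-2h$. The family (\ref{fam}) has $f=(2,2,2,0)$. Put
$$\Gamma_1=\{x_2=x_3=x_4=0\},\quad\Lambda=\{x_3=x_4=0\},\quad G=W\cap\{x_4=0\}.$$
A horizontal curve $C\ne\Gamma_1$ has $H\cdot C\ge-f_2F\cdot C$. For a section $\Gamma$ we put $f_\Gamma=-H\cdot\Gamma$. Since $\Lambda\not\subset W$ and the generic fiber is smooth,
\begin{equation}\label{basic}
3f_2\le h,\qquad f_1\le f_2+f_3,\qquad\mbox{and hence}\quad h\le9f_3.
\end{equation}

If $\Gamma_1\subset W$, the coefficient of $x_1^2$ is a binary form of some degree $\nu$ times a primitive linear form $T$. This $T$ is a section of $H+f_TF$, where $f_T=h-2f_1-\nu$. Either $f_T\ge f_3$, or $T=x_4$ and $f_T=f_4$. We have $\nu=0$ exactly when $W$ is smooth along $\Gamma_1$.

Let $p$ be a smooth point of an integral fiber $S=\{s=0\}$. Take a local section through $p$ as $(1:0:0:0)$. In suitable coordinates the equation is
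\begin{equation}\label{eq}
\Phi=x^2t+xq(y,z,t)+c(y,z,t),\qquad \varphi:=\Phi(1,y,z,0)=\sum_{2\le i+j\le3}a_{ij}y^iz^j.
\end{equation}
Put $T_p=S\cap\{t=0\}$, and let $\equiv$ denote congruence modulo $s$. We call $p$ {\it good} if the total space is smooth along $T_p$. Then
\begin{equation}\label{reg}
\begin{array}{c}\mbox{if the line $L=\{s=z=t=0\}$ is a multiple component of $T_p$,}\\ \mbox{then $a_{20}$ or $a_{30}$ has a simple zero.}\end{array}
\end{equation}
Otherwise the zeros of $\partial\Phi/\partial t$ on $L$ would be singular points.

Let $p$ be good, and let $(\alpha,\beta)$ be $(1,1)$, or $(1,2)$ with $a_{02}\not\equiv0$, or $(2,3)$ with $a_{02}a_{30}\not\equiv0$. Suppose that $\varphi$ has weight $m=\alpha+\beta+1$ when $s,y,z$ have weights $1,\alpha,\beta$. The {\it link} substitutes $(s^\alpha y,s^\beta z,s^mt)$ for $(y,z,t)$ and divides $\Phi$ by $s^m$.

\begin{lemma}\label{link}
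A link raises $h$ by 3, 5 or 9 respectively. The new fiber is integral and its origin $(1:0:0:0)$ is good. The new model is smooth along this fiber except at $o=(0:0:0:1)$, where its equation is $x^2$ plus terms of order at least 3.
\end{lemma}

\begin{proof}
The new $\mc E$ has the local basis $s^{\alpha+\beta}x$, $s^\beta y$, $s^\alpha z$, $s^{-1}t$, which gives the change of $h$. The new fiber is $x^2t+x\psi_2(y,z)+\psi_3(y,z)=0$, and $\psi_3\ne0$ by (\ref{reg}). A singular point of it other than $o$ lies on $x=0$, over a multiple root of $\psi_3$ at which $\psi_2=0$. This happens only for $(1,1)$. If the root is $z=0$, then (\ref{reg}) provides the term $sy^3$, and the total space is smooth there. The remaining claims are read off the substitution.
\end{proof}

A model obtained from $V$ by links is called {\it admissible}. Along a section through $o$ we have $x=O(s^2)$, so all partial derivatives are $O(s^2)$. Hence {\it $\nu\ne1$ on admissible models}.

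\begin{lemma}\label{small}
If $V$ satisfies the $K$-condition, then $f_3\ge2$. If moreover $h\le7$, then $f=(2,2,2,0)$ or $(4,2,2,-1)$. In the first case the sections with $f_\Gamma>0$ lie on $G$ and have $f_\Gamma=2$. In the second case no section has $f_\Gamma=2$.
\end{lemma}

\begin{proof}
If $f_3\le1$, then $x_3,x_4$ give a mobile pencil in $|H+F|=|-K_V-F|$. Let $h\le7$, so that $f_2=f_3=2$ and $f_1\le4$.

For $f=(2,2,2,1)$ the equation is $uc_1+vc_2=0$, with $(u:v)\in\PP^1$. Then $c_1/v$ and a multiple of $x_4^3$ span a mobile pencil in $|-3K_V-F|$. For $f_1=3$ we would get $f_4<f_T<f_3$.

For $f_1=4$ the surface $G$ is given by a binary cubic in $x_2,x_3$ with coefficients of degree $h-6$. It is irreducible, so $h=7$. A section with $f_\Gamma=2$ would lie on $G$ and give a root of this cubic. Finally, for $(2,2,2,0)$ the surface $G\sim H$ is the product of an elliptic curve and $\PP^1$.
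\end{proof}

From now on $M=\frac1n\mc D\sim H+\kappa F$, where $\mc D$ is a mobile system and $g$ is the equation of its general member. The $K$-condition says that always $\kappa\ge2$.

\begin{lemma}\label{ineq}
{\rm(a)} If $\Gamma_1\not\subset W$, then $3\kappa\ge2f_1-f_2+2f_3-f_4$.

{\rm(b)} If $\Gamma_1\subset W$ and $\mu=\mult_{\Gamma_1}M$, then $2\kappa\ge(3-\mu)f_3+\mu f_T+2f_1-h$. For $\mu\le1$ this gives $2\kappa\ge f_1-f_2+f_3\ge2(f_1-f_2)+\nu$.

{\rm(c)} Let also $\nu=0$ and $\mu\le1$. If the leading form of $g$ along $\Gamma_1$ has $n\omega$ zeros on the base, then $\kappa\ge f_1-f_2+\omega$.
\end{lemma}

\begin{proof}
Say that a section of $dH+kF$ has twist $k$. A form of degree $d$ in $x_2,x_3,x_4$ not divisible by $x_4$ has twist at least $df_3$. Apply this to the projection of $\{g=0\}$ from $\Gamma_1$.

In (a) the projection is the resultant of $\Phi$ and $g$ in $x_1$. It has degree $3n$ and twist $n(3\kappa+h-3f_1)$. In (b) the resultant has twist $n(2\kappa+h-2f_1)$ and equals $T^{n\mu}g'$, where $g'$ defines the projection.

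In (c) the conormal bundle $\mc N^*$ has degree $f_1$ and is a quotient of $\bigoplus_{i>1}\mc O(f_1-f_i)$. So its slopes are at most $f_2$. The leading form is a section of $S^{n\mu}\mc N^*\otimes\mc O(n\kappa-nf_1)$.
\end{proof}

\begin{proposition}\label{gor}
Let $W$ be admissible, $f_3\ge2$ and $\kappa<2$. Assume that $W=V$ or that $M$ is canonical on the generic fiber. Then one of the following holds:
\begin{itemize}
\item[1)] $f=(2,2,2,1)$ or $(2,2,2,2)$;
\item[2)] $f=(3,2,2,2)$, and $\Gamma_1$ is a non-Eckardt point of the generic fiber;
\item[3)] $f=(3,3,2,2)$ and $W\ne V$.
\end{itemize}
\end{proposition}

\begin{proof}
If $f_1=f_2$, we may arrange that $\Gamma_1\not\subset W$. When $\Gamma_1\not\subset W$, lemma \ref{ineq}(a) leaves only 1) and $(3,3,2,2)$. So let $f_1>f_2$ and $\Gamma_1\subset W$.

Suppose $f_T<f_3$, so that $T=x_4$ and $\nu=f_2+f_3-f_1$. If $\mu\le1$, then (b) forces $f_1-f_2=1$, $f_3=2$ and $\nu=1$, which is impossible.

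If $\mu>1$, then $W=V$. Moreover $G$ is not swept out by lines through $\Gamma_1$, so the coefficient of $x_1x_3^2$ has degree $f_1+f_4-2f_3\ge0$. The form $g'|_{x_4=0}$ is divisible by the leading form of $g$ along $\Gamma_1$. The quotient has degree $n(3-2\mu)$ and twist $n(\kappa+(1-\mu)(f_1+f_4))$. Hence $\kappa\ge f_3+(\mu-1)(f_1+f_4-2f_3)\ge2$, a contradiction.

Thus $f_T\ge f_3$, and (b) gives $f=(k+1,k,2,2)$. Here $\nu=3-f_T\le1$, so $\nu=0$.

Let $k=2$, and suppose that $\Gamma_1$ is an Eckardt point. Completing the square gives $\Phi=x_1^2T+c$. The fibers of $(x_2:x_3:x_4)$ are plane cubics in $(x_1:u:v)$. Over the curve where $T$ divides $c$, they contain conics disjoint from $\Gamma_1$. These conics are $K$-trivial and sweep out a surface, so $\kappa\ge2$. This leaves 2).

It remains to exclude $f=(k+\eps,k,2,2)$ with $k\ge3$, where either $\eps=1$ and $\nu=0$, or $\eps=0$ and $W=V$. On the ruled surface $\Lambda$ we have $\Gamma_1^2=-\eps$ and
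$$C=W\cap\Lambda\sim3\Gamma_1+(4+\eps-k)F.$$
Let the vertical part $C^v$ consist of $j\le1+\eps$ fibers. Then $W$ is smooth where $C^v$ meets the horizontal part. Indeed, for $\eps=1$ these points lie on $\Gamma_1$ or are nodes of $C$, and $o$ cannot be a node.

A general member $D$ of the pencil $\langle x_3,x_4\rangle\subset|-K_W|$ is normal, is smooth at these points, and has $D|_D=C$. Put $Z=C+\frac12C^v$. On $D$, a vertical component $\ell$ has $C\cdot\ell=1$ and $C^v\cdot\ell=-2$, so $Z\cdot\ell=0$. A horizontal component $B\sim a\Gamma_1+bF$ has $b\le1+\eps-j$, so
$$Z\cdot B=b-a(\eps+k-2)+aj/2\le0.$$
Hence $C$ is not big. But $M|_D\sim C-(2-\kappa)F$ is effective and $C$ is relatively ample, so $C$ is big.
\end{proof}

\subsection{Non-rigid cases.}

\begin{proposition}\label{nonrigid}
$V$ is not rigid in each of the following situations:
\begin{itemize}
\item[(i)] some admissible model has $f_3\le1$;
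\item[(ii)] $V$ has $f_1=2$ and violates the $K$-condition;
\item[(iii)] some admissible model is as in proposition \ref{gor}, 2).
\end{itemize}
\end{proposition}

\begin{proof}
(i) A general member of the mobile pencil in $|-K_W-F|$ has dualizing sheaf $\mc O(-F)$, so it is ruled. The relative Minimal Model Program over this pencil gives another Mori structure.

(ii) Here $|-K_V|$ is free. Mixing it with a little of $M$ gives a terminal mobile pair $(V,M')$ with $K_V+M'\sim-\eps F$. For $c>1$ close to 1, the divisor $K_V+cM'$ is not pseudo-effective, but it is ample and terminal on a general fiber. So its Minimal Model Program ends with another Mori structure.

(iii) We may write $\Phi=x_1^2(ux_2+vx_3)+x_1q+c$. The generic fiber of $(x_2:x_3:x_4)$ is a cubic in $(x_1:u:v)$ with the smooth point $O=(1:0:0)$. If this cubic is singular, $V$ is birational to a conic bundle. Otherwise consider the inversion with origin $O$. The class $F$ cuts out $O+P$, where $P$ is the third point on the tangent at $O$. If the inversion is square, then $2P=0$.

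The point $P$ is given by $(u,v)=(x_3,-x_2)$ and $x_1q_0+c_0=0$, where $q_0,c_0$ are the values of $q,c$. The quartic $q_0$ is non-zero because $\Gamma_1$ is not an Eckardt point. It is prime to $c_0$ because the surface $T=0$ is irreducible. So $P\ne O$, but $P$ specializes to $O$ along $q_0=0$. In characteristic 0 such a point is not torsion.
\end{proof}

\begin{lemma}\label{exc}
Let $W$ be obtained from a variety (\ref{fam}) by the link $(1,1)$ at an Eckardt point $p$. Then $W$ has $f_3\le1$ exactly in case (A). It has $f=(3,2,2,2)$ and contains $\Gamma_1$ exactly in case (B).
\end{lemma}

\begin{proof}
We have $h(W)=9$. The sections of $-K_W-F$ are the sections of $-K_V$ of order at least 3 at $p$. If $t(p)=0$, there are two of them: $s^2t$, and the tangent plane along the section in $G$ through $p$.

Let $t(p)\ne0$. The sections of order at least 2 are spanned by $z$ and $s^2t$. For suitable constants $l_0\ne0$ and $n_2$, the form $l_0z+sl+n_2s^2t$ has order at least 3. If $l=0$, then $h^0(-K_W-F)=1$, so $f_4=1<f_3$. If $l\ne0$, then $h^0(-K_W-F)=0$. In that case $z$, $s^2t$ and $l_0z/s+l+n_2st$ are sections of $-K_W$, independent over $\CC(s)$. So $f=(3,2,2,2)$ and $\Gamma_1=\{z=t=l=0\}$.
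\end{proof}

\begin{corollary}\label{onlyif}
A rigid $V$ satisfies the $K$-condition and is not exceptional.
\end{corollary}

\begin{proof}
Combine the last three statements. If in case (B) the section $\Gamma_1\subset G$ is an Eckardt point of the generic fiber, then (A) holds as well.
\end{proof}

\section{Maximal singularities in a fiber.}

\subsection{Polydiscs.}
Fix a fiber $S$, replace the base by $R=\CC[[s]]$ with fraction field $K$, and call the model $X$. In the lemmas of this subsection $M=\frac1n\{g=0\}$, where $g$ is any form of degree $n$ not vanishing on $S$.

Valuations are divisorial and normalized by $v(s)=1$. The {\it index} of $v$ is the number $N$ for which the value group is $\frac1N\ZA$. Let $A(v)$ be the log discrepancy of $(X,S)$, and put
$$\delta(v)=v(M)-A(v),\qquad\lambda(v)=\delta(v)-1+1/N.$$
The discrepancy of $(X,M)$ is $-N\lambda(v)$. Over $R_N=R[s^{1/N}]$, the valuation $v$ extends to one of index 1 with the same $A$ and $\delta$. A link adds a constant to $\delta$. It also adds a constant to $A$ on valuations whose center contains the new origin.

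We say that $v'$ {\it dominates} $v$ if $\delta(v')\ge\delta(v)$ and $A(v')<A(v)$. We call $v$ {\it minimal} if no valuation of index dividing $N$ dominates it.

In the coordinates (\ref{eq}), the {\it polydisc} $v=(\alpha,\beta)$ is the monomial valuation with rational weights $v(y)=\alpha>0$ and $v(z)=\beta>0$. It has $A(v)=\alpha+\beta$. Put
$$m=v(t)=v(\varphi),\qquad\Delta=m-\alpha-\beta.$$
Initial forms are polynomials on the plane $E_v$ with coordinates $y/s^\alpha$ and $z/s^\beta$, again written $y,z$. We denote those of $\varphi$ and $g$ by $\psi$ and $\bar g$, and often omit non-zero coefficients. {\it Degrees and multiplicities of $\bar g$ are always divided by $n$.} The {\it gap} of $y^iz^j$ is $v(a_{ij}y^iz^j)-m$. The polydisc is {\it cubic} or {\it quadratic} according to $\deg\psi$.

\begin{proposition}\label{local}
Let the mobile boundary $M$ on $V$ be canonical on the generic fiber. After a sequence of links in a given fiber, $\lambda$ attains its maximum at the fiber itself, or at a polydisc at a good point of one of two types:
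\begin{itemize}
\item[I.] $(1,2)$, where $v(a_{20})=1$, $a_{30}=a_{21}=0$ and $a_{11}\equiv a_{12}\equiv0$;
\item[II.] $(\frac13,\frac23)$, where $m=2$ and $\psi$ contains $y^3$ and $z^3$.
\end{itemize}
\end{proposition}

The proof occupies this section. Three facts are used throughout.

{\it B\'ezout.} If the initial form of a surface of degree $e$ is prime to $\bar g$, they have at most $3e$ common zeros, since these lift to the generic fiber. So $\deg\bar g\le3$, and the image of $\{\bar g=0\}$ under $(1:y:z:\psi)$ has degree at most 3.

{\it Concavity.} $v(M)$ is a concave function of the weights. Its left and right derivatives in the direction $(a,b)$ are the maximum and the minimum of $ai+bj$ over the monomials $y^iz^j$ of $\bar g$.

{\it Adjunction.} A polydisc $v$ dominates any other valuation centered on $E_v$ at a place where $(E_v,\bar g)$ is log canonical. In particular this applies along curves of multiplicity at most 1.

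\begin{lemma}\label{nf}
Let $v$ be a polydisc, or a monomial valuation in $y,z,t$ at a singular point $(1:0:0:0)$ of $S$ where $X$ is regular. Write $\Phi=xu+c$ with $c$ free of $x$, and denote initial forms for the weights of $s,x,y,z,t$ by a subscript $v$.

{\rm(a)} If $x\nmid\Phi_v$, then $g$ is a polynomial over $K$ in $x,y,z,t$ whose terms all have weight at least $v(g)$.

{\rm(b)} If $\Phi_v=xu_v$ and $x,u_v,c_v$ is a regular sequence, the same holds with the extra generator $u$, of weight $\wt c$.

{\rm(c)} If $\psi$ is a non-degenerate quadratic form divisible by $y$, then the lines $y=\mathrm{const}$ have total multiplicity at most 2 in $\bar g$.
\end{lemma}

\begin{proof}
In (a) and (b) the weights filter the coordinate ring of $X_K$. The graded ring is the complete intersection over $\CC[s^{\pm1}]$ given by $\Phi_v$, respectively by $u_v$ and $xU+c_v$. In it $x$ is not a zero divisor, and after inverting $x$ we get the graded ring of $v$. So the filtration is that of $v$.

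In (c), rescale by the weights. The fiber becomes a smooth quadric together with the plane $x=0$, and we normalize $g$ to be non-zero on one of them. If $g$ is non-zero on the quadric, the total multiplicity is at most 1. Otherwise the pole order of $\bar g$ along a double line of the fiber is at most the order of $g|_{x=0}$ along it, which is at most 1. So $\bar g$ has at most 2 zeros on a general ruling.
\end{proof}

By (a), a cubic polydisc $v$ and any $v'$ satisfy
\begin{equation}\label{cub}
\delta(v)-\delta(v')\le\max_{\xi=x,y,z,t}\bigl(v(\xi)-v'(\xi)\bigr)-A(v)+A(v').
\end{equation}
In particular $\delta(v)\le\max(\Delta,0)$.

Let $v$ be centered at a smooth point of $S$. Choose coordinates so that $1,y,z$ diagonalize $v$ on their $K$-span. The polydisc $v_0=(v(y),v(z))$ is the {\it hull} of $v$. The center of $v$ on $E_{v_0}$ is an orbit of the Galois group of $R_N$, and it lies on no line.

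Let $v_0$ be quadratic, and let $\tau$ be a linear form whose initial form is a smooth conic. The {\it tube} of depth $e>0$ is the valuation that is monomial in $s,\tau$ along this conic and has value $v_0(\tau)+e$ on $\tau$.

\begin{lemma}\label{conic}
{\rm(a)} Suppose a reduced conic $Z\subset E_{v_0}$, other than two parallel lines, has multiplicity $>1$ in $\bar g$. Then $v_0$ is quadratic, and $\psi$ is the quadratic part of the equation of $Z$.

{\rm(b)} Let $v$ be minimal, of index $N\le3$, and different from its hull. Then $v$ is a tube, or $N=2$ and its center is a pair of conjugate lines. In both cases the center has multiplicity $>1$, so $\deg\bar g>2$.
\end{lemma}

\begin{proof}
(a) The image of $Z=\{\zeta=0\}$ in $\PP^3$ is connected of degree at most 2. So it is planar, and $\psi=\ell\zeta+(\mbox{linear})$. If $\deg\ell=1$, then $\bar g$ has degree 1 in $y,z,\ell\zeta$ by lemma \ref{nf}(a). Restricting to a general line $\ell=\mathrm{const}$ gives a contradiction.

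(b) The pair $(E_{v_0},\bar g)$ is not log canonical along the center. So the center is a conic of multiplicity $>1$, or three points. In the second case, connectedness on $\PP^2$ gives a smooth invariant conic of multiplicity $>1$ through the points.

If the conic is smooth, choose $\tau$ with $v(\tau)$ maximal and take the tube with this value. Its divisor is a quadric cone, on which the center of $v$ lies in no plane. If that center is not the whole cone, it is a curve of degree at least 3. Such a curve has multiplicity at most 1, and then the tube dominates $v$.
\end{proof}

\begin{lemma}\label{move}
Let $\psi=y^2$, and let $v$ be either $v_0$ (with $\tau=z$) or a tube over it. Let $v_r$ be monomial in $y,\tau$ with weights $v(y)-r$ and $v(\tau)-2r$. If the polydisc $(\alpha-r,\beta-2r)$ has $\psi=y^2$ for $0\le r<r_0$, then $\delta(v_{r_0})\ge\delta(v)$.
\end{lemma}

\begin{proof}
On these polydiscs $y,\tau$ are coordinates. A general plane has $v_r$-initial form $\tau+P(y)$ with $P$ a general quadratic. By B\'ezout the monomials $y^i\tau^j$ of $\bar g$ satisfy $i+2j\le3$, while $A(v_r)=A(v)-3r$.
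\end{proof}

In this {\it move}, the gaps of $yz,\ y^3,\ z^2,\ y^2z,\ yz^2,\ z^3$ fall at the rates $1,1,2,2,3,4$.

Next, put $T=\{t=0\}$. By (\ref{eq}), $X\setminus T$ is a finite double cover of $\mathbb A^2_R$. Its involution $\iota$ preserves, up to sign, the 2-form with a simple pole on $T$. Call $v$ {\it crepant} if $v(T)=A(v)$. Then $v^*=\iota v$ is crepant too. Writing $\iota^*(g/t^n)=g^*/t^{n^*}$, we get
\begin{equation}\label{geiser}
n\,\delta_M(v)=n^*\delta_{M^*}(v^*).
\end{equation}
Up to a common summand, the values of $v^*$ on $x,y,z,t$ are $v(c)-v(t)$, $v(y)$, $v(z)$, $v(t)$.

\begin{lemma}\label{node}
{\rm(a)} If $X$ is regular along a curve $C\subset S$, then $\mult_CM\le1$.

{\rm(b)} If $p$ is good and not an Eckardt point, then $\mult_pM\le2$. So polydiscs at $p$ with $\alpha=\beta$ have $\delta\le0$ and $\deg\bar g\le2$.

{\rm(c)} Let $p$ be good and a node of $T_p$. Then polydiscs of index 1 with $\Delta=0$, and tubes over them, have $\delta\le0$.
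\end{lemma}

\begin{proof}
(a) This is clear if $\deg C\ge3$. Otherwise a general surface of degree $\deg C$ through $C$ cuts out a residual curve of degree $2\deg C$. It meets $C$ in a scheme of length $2\deg C$.

(b) The polydisc $v=(1,1)$ is crepant, and $v^*$ has values $(\ge1,1,1,2)$. The function $y/z$ is non-constant on the center of $v^*$, so this center is a curve in $T_p$. Apply (a) and (\ref{geiser}).

(c) We prove $\delta(v)\le0$ for all $M$ and all $v$ of index 1 that are crepant for some plane lifting $T_p$, by induction on $A(v)>0$. By (a) we may assume that the center is a node of $T_p$. It is a smooth point of $S$, as $v(s)=1$.

The hull $v_0$ has $\Delta\le0$. A curve of degree at least 2 is at most simple in the initial form of the plane. So $v_0$ is crepant as well, and $\Delta=0$.

Let $v=v_0$. If it is cubic, use (\ref{cub}). If it is quadratic, then $v(c)>v(t)$ gives $0<A(v^*)<A(v)$, and we use (\ref{geiser}).

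Let $v\ne v_0$. Then $\delta(v_0)\le0$, so $\bar g$ has $(\alpha,\beta)$-degree at most $\alpha+\beta$. A conic as in lemma \ref{conic}(a) has non-degenerate quadratic part, hence weighted degree at least $\alpha+\beta$. So no irreducible conic has multiplicity $>1$, and $v_0$ dominates $v$. The same applies to tubes.
\end{proof}

\begin{lemma}\label{reduce}
Let $v=(\alpha,\beta)$ be a polydisc at a good point, with $\alpha\le\beta$, $\Delta\ge1$ and $m-2\alpha\notin(1,2)$. Then there is a link with weights $(\alpha_1,\beta_1)\le(\alpha,\beta)$. Both inequalities are strict if $v$ is quadratic or $\Delta\ge2$. The link turns $v$ into $(\alpha-\alpha_1,\beta-\beta_1)$ and lowers $\Delta$ by 1.
\end{lemma}

\begin{proof}
We have $a_{11}\equiv0$, $v(a_{20})\ge m-2\alpha\ge1$ and $m\le3\beta$. If $m-2\alpha=1$, then $\alpha=\beta\ge1$ and $a_{02}\equiv0$, and we take $(1,1)$.

Otherwise $v(a_{20})\ge2$. By (\ref{reg}), either $a_{21}\not\equiv0$ or $v(a_{30})\le1$. So $\alpha\ge\Delta$ or $\alpha\ge m-2\alpha-1$, and in both cases $\alpha\ge1$. If $a_{02}\equiv0$, take $(1,1)$. If not, $\beta\ge\alpha+\Delta$. Then take $(1,2)$ when $a_{30}\equiv0$. When $a_{30}\not\equiv0$, we have $\alpha\ge m-2\alpha\ge2$, and we take $(2,3)$. The same inequalities give the strictness.
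\end{proof}

\begin{lemma}\label{deg2}
A quadratic polydisc $v$ has $\deg\bar g\le2$ in each of these cases.

{\rm(a)} It lies at a good point, $\psi=y^2+z^2$, $v(a_{20})=1$ and $v(a_{02})=0$. Then also $\delta(v)\le\frac12$.

{\rm(b)} It has index 1, $\psi=y^2$, and $yz^2$ or $z^3$ has gap 1. Then also $(\alpha-1,\beta-1)$ dominates $v$.

{\rm(c)} It has index 1, $\psi=y^2$, $z^3$ has gap 2, and $z^2$, $yz^2$ have gaps $\ge2$.
\end{lemma}

\begin{proof}
(a) Add to $x$ a linear form over $R$ so as to maximize $\wt c$. Then $c_v$ is prime to the irreducible form $z^2+sy^2$. As $(0:1:0:0)$ is not a singular point of $X$, we have $\wt c\le4\alpha+1$. So $c_v$ is at most linear in $t$, and lemma \ref{nf}(b) gives both claims.

(b) Rescale $y,z,t$ by the weights $\alpha-1$, $\beta-1$, $m-2$. The tangent section at the origin becomes $xy^2+\psi_3=0$ with $y^2\nmid\psi_3$. It is singular only at the origin, so lemma \ref{node}(b) applies.

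(c) Absorb $y^3$ and $y^2z$ into $x$. Then $\wt c=m+2$, and $c_v$ contains $z^3$ and is at most linear in $t$. Apply lemma \ref{nf}(b).
\end{proof}

\subsection{Valuations of index 1.}\label{one}
We begin the proof of proposition \ref{local}. Links of the Sarkisov program centered in fibers lead to a Mori fibration $V_1/\PP^1$ with the same generic fiber on which $M$ is canonical. Its fiber maximizes $\lambda$ and has index at most 3 by \cite{MP}.

Among the maximizers choose $v$ with the least index $N\le3$, and then with the least $A$. It is minimal, and we may assume $\lambda(v)>0$. By lemma \ref{node}(a) its center is a point.

Here let $N=1$. Then the center is a smooth point of $S$, and $v$ is its hull $v_0$ or a tube. By lemma \ref{reduce}, links make $\Delta\le0$. If $v$ is a cubic polydisc, then (\ref{cub}) and minimality show that $v$ is the last fiber.

So let $v_0$ be quadratic. Its weights stay positive, and $\delta(v)>0$ on the new model by minimality. Put $d=\beta-\alpha\ge0$. Lemma \ref{node}(b) excludes $d=0$, and lemma \ref{node}(c) excludes the monomial $yz$ from $\psi$. Thus $d\ge1$ and $\psi=y^2$.

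The gaps of $z^2,y^2z,yz^2,z^3$ are at least $d-\Delta$, $\alpha-\Delta$, $\beta-\Delta$, $\beta+d-\Delta$. A move with $r_0=1$ would contradict minimality. Therefore
$$\Delta=0,\quad v(a_{20})=d,\quad a_{11}\equiv0,\quad\mbox{and either }\alpha=1\mbox{ or }(d=1,\ a_{02}\not\equiv0).$$

{\it The line $L$ is not a simple component of $T_p$.} Suppose it is. Then $v(a_{30})\ge d$, and $S+T$ has normal crossings along $L\setminus p$. The crepant valuations of index 1 centered there are the monomial valuations $w_k$ along $L$ with $w_k(t)=k$. The values of $\iota$ give $v_0^*=w_{\alpha+d}$ and $w_d^*=w_d=(0,d)$. By lemma \ref{node}(a) and (\ref{geiser}), $\delta(v_0)\le\delta(w_d)\le0$. Concavity gives $\deg\bar g\le2$, which also excludes tubes.

In the remaining cases $d=1$. If $L\not\subset S$, then $a_{30}\not\equiv0$, so $\alpha\ge2$ and $a_{02}\not\equiv0$. If $L$ is multiple, this follows from (\ref{reg}).

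{\it The valuation $v$ is not a tube.} Move a tube of depth $e\ge1$ to the first $r$ at which $\psi$ changes, and call that polydisc $w$. Over $w$, the tube has weights $(r,2r+e)$ in $y,\tau$. Let $k$ be the multiplicity of the curve $\bar\tau=0$ in $\bar g$ on $E_w$.

If $a_{02}\not\equiv0$, then $r=\frac12$ and lemma \ref{deg2}(a) applies to $w$. So $k\le1$, and the rest of $\bar g$ meets the conic in at most $4(1-k)$ points. Hence
$$\delta(v)\le\tfrac12+k(1+e)+2(1-k)-\tfrac32-e=(1-k)(1-e)\le0.$$
Otherwise $\alpha=1$, and either $r=\frac23$ with $\psi=y^2+yz^2$, or $r=\frac34$ with $\psi=y^2+z^3$. Then $\delta(w)\le r$, and $\bar\tau=0$ is an irreducible plane section of the cubic surface of $w$. Hence $k\le1$ and
$$\delta(v)\le r+k(2r+e)+3r(1-k)-3r-e=(1-k)(r-e)\le0.$$

So $v=(\alpha,\alpha+1)$, and we examine $v^*$.

Let $L\not\subset S$. Then $v^*$ has values $(0,1,2,\alpha+2)$, and the equation gives $v^*(y')\ge2$ for $y'=y+a_{20}/a_{30}$. So $v^*$ lies over the crepant polydisc $w=(2,2)$ in $y',z$. On $E_w$ the curve $\bar t=0$ is a smooth parabola. Being crepant, $v^*$ equals $w$ or is centered on this parabola. Lemma \ref{node}(b) gives $\delta_{M^*}(v^*)\le0$, a contradiction.

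So $L$ is multiple. Change $x$ to make $a_{30}=a_{21}=0$. Then $v^*$ has values $(\ge1,0,1,\alpha+1)$ and is centered at $p'=(0:1:0:0)$. The blow-up $w$ of $p'$ is crepant, with $\bar t=x+a_{12}z^2$. So $v^*=w$ if $\alpha=1$, and otherwise $v^*$ is centered on $\bar t=0$. If $a_{12}\not\equiv0$, lemma \ref{node}(b) at $p'$ again gives a contradiction.

Thus $a_{12}\equiv0$. Then $w$ is a cubic polydisc at $p'$, with form
$$\psi'=a_{03}z^3+k_1z^2+x(a_{02}z^2+k_2z+k_3x).$$
The line $x=0$ has multiplicity at most 1 in $\bar g^*$. Indeed, if $a_{03}\not\equiv0$, its image is a twisted cubic. Otherwise $a_{02}\not\equiv0$, and $\psi'$ is linear on the conics $a_{02}z^2+k_2z+k_3x=\mathrm{const}$, which meet the line twice. So $\delta(v)\le\delta(1,2)$ by (\ref{geiser}). By minimality $\alpha=1$, and $v$ is of type I.

\subsection{Valuations of index 2 and 3.}

\begin{lemma}
The pair $(V,M)$ is canonical at the singular points of $S$.
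\end{lemma}

\begin{proof}
Suppose it is not canonical at $p=(1:0:0:0)$. Then $y,z,t$ are local coordinates, and $\Phi=xu+c$ with $u=-sx^2+sx(\ldots)+q(y,z,t)$. Since $\mult_pM\le\frac32$, Kawakita's weights $1\le a\le b$ satisfy $b>2a$.

Let $\zeta$ be the coordinate of weight $b$, and let $t$ be its linear part. Let $w_k$ have weights $(1,1,k)$ in $y,z,\zeta$. Then $w_k(M)>k+1$ for $k=b/a$, while $w_2(M)\le3$. Therefore $w_3(M)>3$, and $w_k(M)$ has slope $>1$ for $1\le k\le2+\eps$.

Let $q_0$ be $q(y,z,0)$ modulo $s$. If $q_0=0$, the line $t=0$ on the blow-up of $p$ lies on the transform of $S$ and has multiplicity $>1$ in $M$, or else $\mult_pS=3$. Either way $\mult_p(M\cdot S)>3$, which is impossible. So $q_0$ is the $w_2$-initial form of $s$. By B\'ezout the curve $\{q_0=1,\ \bar\zeta=0\}$ has degree at most 2. After adding a multiple of $sx$ to $t$, we are left with two cases.

{\it Case $q_0=yz$, $\bar\zeta=t$.} Change $x$ so that $c(y,z,0)\equiv c_0y^3+c_3z^3$. If, say, $c_0\ne0$, apply lemma \ref{nf}(a) with weights $(1,2,3)$ on $y,z,t$. If $c_0=c_3=0$, take weights $(1,1,3)$. Regularity at the two points $x=t=yz=0$ shows that $\wt c=5$ and that lemma \ref{nf}(b) applies. Both valuations are at least $w_3$ and are at most 3 on $M$, a contradiction.

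{\it Case $q_0=z^2$, $\bar\zeta=t+\mathrm{const}\cdot yz$.} Change $x$ so that $c$ is linear in $z$ modulo $s$. By regularity, $c$ has $w_2$-weight at most 5. If its initial form is prime to $z$, lemma \ref{nf}(b) gives $\deg_t\bar g\le1$, which contradicts the slope. Otherwise the initial form is $y^2z$ or $tyz$. Take weights $(1,2,3)$. For $y^2z$, lemma \ref{nf}(a) applies. For $tyz$, the form $q$ contains $ty$, as $S$ is not singular along $z=t=0$. So lemma \ref{nf}(b) applies with $\wt c=6$. Again $w_3(M)\le3$.
\end{proof}

So for $N\in\{2,3\}$ the center of $v$ is a smooth point of $S$. Call $\delta(v)-\delta(v')$ the {\it loss} at $v'$. By the choice of $v$, {\it the loss at any valuation of index 1 exceeds $1-1/N$}. We go through the cases of lemma \ref{conic}(b), and no longer assume $\alpha\le\beta$. Braces denote fractional parts.

\medskip\noindent{\bf 1. Polydiscs.}
Since $\deg\bar g\le3$, the loss at $v-(a,b)$ is at most $3\max(0,a,b)-a-b$. Rounding the weights therefore excludes everything except $N=3$, $\{\alpha\}=\frac13$, $\{\beta\}=\frac23$. Put $v'=v-(\frac13,\frac23)$ and $v''=v-(\frac13,-\frac13)$. If $v$ is quadratic, then $\psi$ is a monomial, and the gaps are known modulo 1.

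If $\psi=yz$, it stays so on the open segment to $v''$. By lemma \ref{nf}(c) the loss is at most $\frac23$.

If $\psi=z^2$, the move with $r_0=\frac16$ is possible. It leads to fractional parts $(0,\frac12)$, and rounding up loses at most $\frac12$.

If $\psi=y^2$, either the move with $r_0=\frac13$ is possible, or $z^3$ has gap $\frac13$ and lemma \ref{deg2}(b) applies over $R_3$. Both contradict minimality.

So $v$ is cubic. By (\ref{cub}) the loss at $v'$ is at most $\frac23$ unless $\psi$ contains $z^3$. Likewise the loss at $v''$ is at most $\frac23$ unless $\psi$ contains $y^3$. Hence $\Delta$ is a positive integer, and links make it 1. Then $v(a_{30})=1+\beta-2\alpha\ge0$ and $v(a_{03})=1+\alpha-2\beta\ge0$. This forces $v=(\frac13,\frac23)$, which is type II.

\medskip\noindent{\bf 2. Tubes.}
If $\alpha,\beta\in\ZA$, round the depth up. Otherwise the conic is Galois invariant, which leaves three possibilities.

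{\it A parabola, $\psi=y^2$.} If $\{\alpha\}=\frac13$, argue as for polydiscs. If $\{\alpha\}=\frac23$, round $v(\tau)$ and $v(y)$ to the nearest integers. Each step loses at most $\frac13$. If $\{\alpha\}=\frac12$, then $\beta\in\ZA$. The move with $r_0=\frac12$ is then possible unless lemma \ref{deg2}(b) or (c) applies over $R_2$.

{\it $N=2$, $\psi=y^2+z^2$ and $\beta-\alpha\notin\ZA$.} Links make $\Delta=\frac12$, and lemma \ref{deg2}(a) gives $\deg\bar g\le2$. This also excludes a pair of conjugate crossing lines.

{\it A hyperbola, with $\{\alpha\}=a=1/N$ and $\{\beta\}=1-a$.} Rescale by the integer parts of the weights, and divide $\tau$ by $s^{m-1}$. There are formal coordinates $\xi,\eta,\tau$ in which $s$ is $\xi\eta+\tau$ up to a unit, and $v$ has weights $(a,1-a,1+e)$. Lower the third weight to $b+a$, with $b\ge1$ the largest possible integer. A conic has multiplicity at most $\frac32$, so this loses at most $(1-a)/2$.

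Let $l$ be a general linear form in the rescaled $y,z$. The plane section $\tau=s^bl$ contains an annulus, whose radii correspond to the weights $(r,1-r,b+\min(r,1-r))$ for $0\le r\le1$. The value of $M$ along it is concave in $r$. By B\'ezout its slope changes by at most 3 in total. So at one of the ends, both of index 1, the further loss is at most $3a(1-a)-a$. The two bounds add up to $1-a$ for $a=\frac12$ and for $a=\frac13$, a contradiction.

\medskip\noindent{\bf 3. Parallel lines.}
Now $N=2$, $\{\alpha\}=\frac12$, and the lines $y=\pm1$ on $E_{v_0}$ have multiplicity $>1$. Their images are lines, so $\psi=z\,a(y)+b(y)$.

Suppose $a\ne0$. If $\psi$ is quadratic, lemma \ref{nf}(c) gives a contradiction. If $\psi$ is cubic, there are curves $z=P(y)+\mathrm{const}$ on which $z$ and $\psi$ have degree at most 2 in $y$, and lemma \ref{nf}(a) gives one. So $\psi=y^2$ or $y^3$.

We pass to $R_2$ and rename its parameter $s$, so that weights and gaps are integers. Let $Y$ be the model obtained by rescaling with $(\alpha,\beta-1)$. The two extensions $v_\pm$ of $v$ are centered at its points $p_\pm=(\pm1,0)$. We claim that
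\begin{equation}\label{two}
\mult_{p_\pm}M>2\quad\mbox{on }Y.
\end{equation}
The hull of $v_\pm$ is $(k,1)$ in linear coordinates $y_\pm,z$. If $k=1$, the claim follows from minimality and lemma \ref{conic}(b).

Let $k\ge2$, and put $w_r=(k-2r,1-r)$. For $r<1$, a general quadric $y_+y_-=\mathrm{const}\cdot s^kz^2$ cuts a parabola on each of the two conjugate polydiscs. By B\'ezout, the monomials of $\bar g$ on $E_{w_r}$ satisfy $2i+j\le3$. So $w_1$ dominates every such $w_r$, and a smooth conic of multiplicity $>1$ requires $\psi=z^2$. A tube can therefore be moved until $r=1$, or until $\psi$ changes, where $w_r$ dominates it. This contradicts minimality and proves (\ref{two}).

It remains to look at the gaps at $v_0$.

Suppose those of $z^2,yz^2,z^3$ are at least $2,2,3$. Then the curve $z=0$ through $p_\pm$ on the fiber of $Y$ is not a line. A general plane through both points bounds the sum of the multiplicities by 3, against (\ref{two}).

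Otherwise, if $\psi=y^2$, the gap of $z^2$ is even. So lemma \ref{deg2}(b) or (c) gives $\deg\bar g\le2$, which is false. Hence $\psi=y^3$, the gap of $yz^2$ is even, and three cases remain.

If $z^3$ has gap 1, the blow-up of the line $y=1$ is a cubic polydisc with the same $\Delta$ as $v_0$. By (\ref{cub}), $M$ has multiplicity at most 1 along this line, so $v_0$ dominates $v$.

If $z^2$ has gap 1 and $z^3$ has gap $\ge2$, consider the polydisc $(1,1)$ at $p_+$. It has $\psi=z^2$. After absorbing $z^3$ into $x$, the form $c$ has weight 4 and contains $sy^3$. Lemma \ref{nf}(b) contradicts (\ref{two}).

Finally, let $z^3$ have gap 2 and $z^2$ gap $\ge2$. On $Y$ we have $\varphi=z^3+sy^3$ modulo $(sz,s^2)$. Let $t_\pm$ be the tangent planes along sections through $p_\pm$. The forms $t_+,\ t_-,\ t+sy,\ z$ have orders $(3,1,2,1)$ at $p_+$ and $(1,3,2,1)$ at $p_-$, and they diagonalize both orders. Both initial forms of $\Phi$ contain $z^3$. So the representative of $g$ of degree at most 2 in $z$ computes both orders. On each monomial they add up to at most $4n$. By (\ref{two}), all coefficients are then divisible by $s$, which is absurd.

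This completes the proof of proposition \ref{local}. \qed

\section{Results about rigidity.}

In this section $V$ satisfies the $K$-condition and is not exceptional. An admissible model $W\ne V$ has $h\ge9$. So every admissible model has $f_3\ge2$, by (\ref{basic}) and lemmas \ref{small} and \ref{exc}.

\begin{proposition}\label{nongor}
Let $W$ be admissible, and let $M\sim H+\kappa_WF$ be canonical on the generic fiber. Let $v_i$ be polydiscs in distinct fibers, $k$ of type I and $j$ of type II, with $k+j\ge1$. Then $\kappa=\kappa_W-\sum\lambda(v_i)$ is at least 2.
\end{proposition}

\begin{proof}
{\bf 1. The models.} For type I, the point $p'=(0:1:0:0)$ is an Eckardt point, and the coefficient $b$ of $y^2t$ is a unit. Put $x'=x+bt/a_{20}$ and write $\Phi=x'u+c'$. Then $\wt c'=6$ and
$$c'_v|_{y=0}=z^2(a_{03}z-a_{02}bt/a_{20})\ne0.$$
So lemma \ref{nf}(b) applies. As generators we take $x,y,z,t$, of weights $0,1,2,3$, and
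$$g_0=a_{20}u=a_{20}(xt+q)-bt^2,$$
of weight 7. After rescaling they define the complete intersection $u=s^3U$, $x'U+c'=0$ in $\PP(1,1,1,1,2)$. For type II the generators are $x,y,z,t$, of weights $0,\frac13,\frac23,2$.

Let $W'$ be obtained by making these replacements in all the chosen fibers, and put $H'=-K_{W'/\PP^1}$. Let $W_0$ be the cubic model obtained by rescaling only $x,y,z,t$, with invariants $f'_i$ and $h'$. Its fibers of type I are unions of a quadric cone and the plane $x'=0$.

If $j>0$, we work on a Galois cover of the base with ramification index 3 at the fibers of type II. We divide all degrees by the degree of the cover, and let $-f'_i$ be the Harder--Narasimhan slopes. The filtration descends to $\CC(\PP^1)$, so lemma \ref{ineq}(b) and the inequality $e:=h'-3f_2'\ge0$ keep their proofs. From the weights,
$$h'=h+6k+j,\qquad H'^3=-2h'+\tfrac32k,\qquad M\sim H'+(\kappa-\tfrac23j)F.$$

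For a section $\Gamma$, let $d_i$ be the maximum of $(v_i(\xi)-\ord_\Gamma\xi)/\deg\xi$ over the generators $\xi$. Then $H'\cdot\Gamma=-f_\Gamma-3k-j+\sum d_i$. The equations of $W$ and $g_0$ give the following values, according to where $\Gamma$ meets the fiber.
$$\begin{array}{c|ccc}
 &\mbox{at }p&\mbox{on }L\setminus p&\mbox{off }L\\ \hline
\mbox{type I}&0,\ 1\mbox{ or }\ge\frac32&\ge2&\ge3\\
\mbox{type II}&0&1&2
\end{array}$$

We also need the order $\omega_i$ to which the leading form of $M$ along $\Gamma$ vanishes at this fiber. Recall that $\mult_\Gamma M\le1$. If $d_i=0$, the weights of $v_i$ give $\omega_i\ge\lambda(v_i)+1$. If $\Gamma$ meets $L$, use the valuation $(0,\frac12)$. It is at least 1 on $t$ and at least 2 on $g_0$, hence at least $\frac12+\lambda(v_i)$ on $M$ by lemma \ref{nf}. So $\omega_i\ge\lambda(v_i)$.

\smallskip{\bf 2. A negative section.} Assume $\kappa<2$. The effective cycle $M^2$ on $W'$ has degree 3 over the base. So it has a horizontal component $C$ with
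\begin{equation}\label{neg}
3\,\frac{H'\cdot C}{F\cdot C}<12-2h'+\tfrac32k-4j.
\end{equation}
If $h=6$, then $j=0$. Indeed, a triple line would meet $G$ at an Eckardt point.

Suppose $H'\cdot C\ge-f'_2F\cdot C$. Then $h+e+\frac92k+5j<12$, so $h=6$, $k=1$ and $e=0$. Now $\Lambda\cap W_0$ contains a section of tautological degree at most $-4$. On $V$ it lies on $G$ and has $\ord z\ge1$ and $\ord t\ge2$. So it passes through $p$ or $p'$, and $p'$ is excluded by (A). If it has $d=0$, it satisfies (\ref{neg}) with $H'$-degree $-5<-f'_2$, and we take it as $C$. Otherwise step 5 applies.

So we may assume that $C=\Gamma$ is the section $\Gamma_1$ of $W_0$, and that $a:=f'_1-f'_2>0$. Put $\Theta=2h-3f_\Gamma$. Then (\ref{neg}) reads
\begin{equation}\label{cost}
\Theta+\tfrac32k+3j+3\sum d_i<12.
\end{equation}

\smallskip{\bf 3. All $d_i$ vanish.} If $k>0$, then $e>0$. For otherwise $\Lambda$ would meet $W_0$ only along $\Gamma$, and so would miss the plane $x'=0$.

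Suppose $\Gamma$ passes through a singular point of $W$. Then $h\ge9$ and $\nu\ge2$. In a fiber of type I, the resultant of lemma \ref{ineq}(b) on $W_0$ has a pole of order at most $\frac32n$, coming from the plane. Therefore
$$2(\kappa-\tfrac23j)+\tfrac32k\ge2a+2.$$
On the other hand, (\ref{neg}) says $h+e+\frac92k+5j<12+3a$. Together these give $j=0$, $k\le2$ and $a\le k$. Then $k=1$ and $h+e\le10$. Since $e\equiv h\pmod 3$, we get $e=0$, a contradiction.

So $W$ is smooth along $\Gamma$. If $f_\Gamma>f_2$, lemma \ref{ineq}(c) gives $\kappa\ge2$. Otherwise (\ref{cost}) and lemma \ref{small} leave $j=0$ and $(h,f_\Gamma)=(6,2)$, $(9,3)$ or $(8,2)$. In the first two cases $f'_1=f_\Gamma+3k$ and $f'_2<f_\Gamma+2k$. So lemma \ref{ineq}(c) on $W'$ gives $\kappa\ge a\ge2$. In the third case $k=1$, and step 6 applies.

\smallskip{\bf 4. Some $d_i$ is positive.} Then $\Theta\le7$. If $f_\Gamma\le f_2$, we get $h=6$, $k=1$, $d=1$, and step 5 applies. Otherwise $\Gamma$ is also the section $\Gamma_1$ of $W$, and
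$$\Theta=2(h-3f_2)+3(f_2-f_3)+3(f_2+f_3-f_1).$$
The first two terms do not both vanish, or $G$ would be given by a binary cubic with constant coefficients. So $\nu\le f_2+f_3-f_1\le1$, whence $\nu=0$.

If $f_2+f_3-f_1=1$, then $f_4+1=f_T\ge f_3$. This forces $f=(3,2,2,1)$, $k=1$, $j=0$ and $d=1$, and step 6 applies.

Let $f_1=f_2+f_3$. If $\Gamma$ meets all the lines $L$, lemma \ref{ineq}(c) gives $\kappa\ge f_3\ge2$. If not, (\ref{cost}) forces $\Theta=2$, $k=0$, $j=1$ and $d=2$. As $\lambda\le\frac13$, the same lemma gives $f_3=2$, so $f=(4,2,2,-1)$. Then $h'=8$, $f'_1=3$, $f'_2\le\frac83$ and $f'_4\le0$, so $f'_3\ge\frac73$. Lemma \ref{ineq}(b) gives $2(\kappa-\frac23)\ge\frac83$, that is, $\kappa\ge2$.

\smallskip{\bf 5. The case $h=6$.} Here $k=1$, and a section $\Gamma\subset G$ passes through $p$ with $d>0$. The surface $G$ is transversal to $L$, so $s,z$ are coordinates on it. For the weights $(1,2)$, the divisor $M|_G$ has order at least $3+\lambda$, and $\Gamma$ has order 1.

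Write $M|_G=a_1\Gamma+a_2F_p+Z$, where $Z$ contains neither $\Gamma$ nor the fiber $F_p$, and let $r=\mult_pZ$. Intersecting with $F$ and with $\Gamma$ gives $r\le3-a_1$ and $r\le\kappa_W-2-a_2$. Hence
$$3+\lambda\le a_1+a_2+2r\le1+\kappa_W,$$
that is, $\kappa\ge2$.

\smallskip{\bf 6. The case $h=8$.} Here $k=1$, $j=0$, $d\le1$, $h'=14$, $H'\cdot\Gamma=-5$ and $f'_2\le4$. Let $D\subset W'$ be a general plane section through $\Gamma$ of class $H'+4F$. We compute on its normalization. We have $\Gamma^2=-4$ and $M^2\cdot D=6\kappa-\frac{29}2$. If $d=0$, then $\Gamma$ is the only base curve of these surfaces.

If $d=1$, then $\Gamma$ meets the fiber of $W_0$ at a point with $x'=y=0$ and $z\ne0$, where $c'_v$ vanishes. So $a_{02}\not\equiv0$, the zero is simple, and $t\ne0$ there. Over this point lies a curve $\ell\cong\PP(1,2)$ in $W'$, with $H'\cdot\ell=\frac12$. Along its affine part $y,U,s$ are coordinates, and the base ideal is $(y-y_\Gamma,\ s(U-U_\Gamma))$. So another member cuts out on $D$ the curve $\Gamma+\ell$ plus a mobile curve, and $\Gamma\cdot\ell=1$. This gives $\ell^2\le-\frac12$.

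Write $M|_D=\mu\Gamma+\eta\ell+M'$ with $M'$ mobile, where $\eta=0$ if $d=0$. Then
\begin{align*}
0\le M'^2&\le(6-2\mu)(\kappa-2)-\tfrac52+6\mu-4\mu^2+\eta(2\mu-1)-\tfrac12\eta^2\\
&\le(6-2\mu)(\kappa-2)-2(1-\mu)^2.
\end{align*}
As $\mu\le3$, this is impossible for $\kappa<2$.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
Corollary \ref{onlyif} gives one implication. For the other, let $\chi:V\dasharrow V'$ be a non-square map onto a Mori fibration. Let $\mc D$ be the transform of a very ample system $|-n'K_{V'}+A'|$, where $A'$ is pulled back from an ample divisor on the base. Composing $\chi$ with birational involutions of the generic fiber, we may assume that $M=\frac1n\mc D\sim H+\kappa_VF$ is canonical there \cite{Ma}.

On the fibration $V_1$ of section \ref{one}, the pair is canonical and $K+M\sim(\kappa-2)F$. Here $\kappa$ is $\kappa_V$ minus the sum of the maxima of $\lambda$ over all fibers. If this class were nef, $V_1\dasharrow V'$ would be an isomorphism of fibrations by \cite[Theorem 4.2]{C1}. So $\kappa<2$.

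Take the admissible model $W$ given by proposition \ref{local}. Proposition \ref{nongor} excludes types I and II, so $M\sim H+\kappa F$ on $W$. By the $K$-condition $W\ne V$, so $h(W)\ge9$. Proposition \ref{gor} leaves two cases.

In case 2), $h(V)=6$ and there is a single link, of weights $(1,1)$. So $V$ is exceptional by lemma \ref{exc}. In case 3), $V$ has $f=(4,2,2,-1)$, and again there is a single link $(1,1)$. This link raises $f_4$ by at most 2, so it cannot produce $(3,3,2,2)$. Both cases are impossible, and $V$ is rigid.
\end{proof}

\end{document}
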